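# A Banach lattice whose hyperplanes are not isomorphic to Banach lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a separable reflexive Köthe function space $X$ on $[0,1]$ on which every operator is the sum of a multiplication operator and a strictly singular operator. Every isomorphism of $X$ onto a Banach lattice differs by a strictly singular operator from an isomorphism of the form $f\mapsto a\cdot f\circ\sigma$. Consequently no hyperplane of $X$ is isomorphic to a Banach lattice. This answers the hyperplane problem for Banach lattices in the negative.

## 1. Introduction

Our purpose is to prove the following theorem, whose three parts appear below as Theorems 5.2, 6.3 and 7.1. Scalars are real, subspaces are closed, and $\lambda$ is Lebesgue measure on $[0,1]$.

**Theorem 1.1.** *There is a separable reflexive Köthe function space $X$ on $([0,1],\lambda)$ with the following properties.*

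*(1) Every operator on $X$ is the sum of a multiplication operator and a strictly singular operator.*

*(2) Let $U$ be an isomorphism of $X$ onto a Banach lattice $Y$, represented as a Köthe function space. Then there is an isomorphism $V$ of $X$ onto $Y$, of the form $Vf=a\cdot f\circ\sigma$, such that $U-V$ is strictly singular. In particular $Y$ is lattice isomorphic to $X$.*

*(3) No proper subspace of finite codimension in $X$ is isomorphic to a Banach lattice.*

Part (3) settles the *hyperplane problem for Banach lattices*, which asks whether every hyperplane of a Banach lattice is isomorphic to a Banach lattice. It is recorded as open in the survey of de Hevia and Tradacete [9]. We also show that no disjoint sequence in $X$ spans a complemented subspace (Theorem 7.2). This answers the question, raised in [4], whether every reflexive Banach lattice contains a complemented positive disjoint sequence.

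The hyperplane problem is the case of codimension one in the complemented subspace problem for Banach lattices. The general problem was answered negatively in [8], using a nonseparable space of Plebanek and Salguero-Alarcón [17]. Acuaviva [1] has since found separable counterexamples inside $L_1$. These examples have infinite codimension.

Codimension one presents different obstacles. All hyperplanes of a Banach space are isomorphic to each other. So the answer is positive whenever the lattice has an ideal of codimension one. This covers the space of Gowers [5] and the $C(K)$-spaces of Koszmider [13], although these are not isomorphic to their hyperplanes. The answer is also positive whenever the lattice has a complemented copy of $c_0$ or of some $\ell_p$. A counterexample must therefore be nonatomic and have very few projections. We know of no earlier nonatomic lattice satisfying (1) and (2); see [10] for the background on uniqueness of lattice structure.

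Our approach has a parallel in the work of Kalton and Randrianantoanina [11] on isometries of rearrangement-invariant spaces, which exploits the many symmetries of a nonatomic space in two ways. First, a vector and a functional are multiplied by the same arbitrary sign function. This excludes contractively complemented hyperplanes unless there is a Hilbertian band. Second, an isometry is composed with a random symmetry, and averaging shows that only one weighted composition survives.

Signs and averaging also appear in our study of isomorphisms. In Section 5 a random sign separates a vector from a functional while retaining a fixed part of the action of an operator. In Section 6 we average the product of a random sign of $Y$ with the corresponding sign of $X$, and this produces $V$.

We build the inequalities that we need into the norm. The tools for this are known:

- the coding of Maurey and Rosenthal [16];
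- the methods of Schlumprecht [19] and of Gowers and Maurey [6], in the form presented in [2];
- a diagonal embedding in the manner of Davis [3].

The sequence space analogue of (1), that every operator on Gowers's space is diagonal plus strictly singular, is in [7]. The argument of Section 5, including the splitting of supports, has its atomic counterpart there. We prove all the estimates that we use.

The example is close to the isometric situation of [11]. After a lattice renorming, a hyperplane of $X$ is the range of a projection of norm at most $1+\epsilon$. By the results of [11], norm one is impossible (Proposition 7.3).

## 2. Preliminaries on Köthe function spaces

A *Köthe function space* on a probability space $(\Omega,\mu)$ is a Banach space $Y$ with $L_\infty\subset Y\subset L_1$, such that $|f|\le |g|$ and $g\in Y$ imply $f\in Y$ and $\|f\|\le\|g\|$. If $Y$ is order-continuous, then the simple functions are dense, and $\|\chi_Bf\|\to0$ as $\mu(B)\to0$ for each $f\in Y$.

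Sets are identified modulo null sets. We write $M_\phi$ for multiplication by $\phi$, $M_A$ for $M_{\chi_A}$, and $Y(A)$ for the range of $M_A$. We put $\langle f,\psi\rangle=\int f\psi$. A *sign* is a measurable function with values $\pm1$. A *dyadic set* is a finite union of dyadic subintervals of $[0,1]$.

An operator is *strictly singular* if it is bounded below on no infinite-dimensional subspace. We use the following standard facts.

**(F1)** A Banach lattice is reflexive if and only if it contains no copy of $c_0$ or $\ell_1$.**(F2)** A reflexive Banach lattice is order-continuous. If it is also separable, it is lattice isometric to a Köthe function space on a probability space.

**(F3)** The strictly singular operators form an operator ideal. If $S$ is strictly singular and $\eta>0$, then every infinite-dimensional subspace has an infinite-dimensional subspace on which $S$ has norm at most $\eta$. If $S$ maps a space into itself, then $I-S$ is Fredholm of index zero.

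For (F1) and (F2) see [15], Section 1.a and Theorems 1.b.14 and 1.c.5. For (F3) see [14], Section 2.c.

**Lemma 2.1.** *Let $Y$ be an order-continuous Köthe function space, and let $\mathcal A$ be an algebra of sets dense in the measure algebra. If an operator $R$ on $Y$ commutes with $M_A$ for all $A\in\mathcal A$, then $R=M_\phi$ for some $\phi\in L_\infty$.*

*Proof.* Put $\phi=R1$. Then $Rf=\phi f$ for all $\mathcal A$-simple $f$. These functions are dense, and norm convergence implies convergence in measure, so the identity holds for all $f$. Testing on indicator functions gives $|\phi|\le\|R\|$. ∎

Let $Y$ be a Köthe function space on $[0,1]$. We call an operator $S$ on $Y$ *diffuse* if, for all $f\in Y$, $\psi\in L_\infty$ and $\eta>0$, there is a dyadic set $B$ with
$$\langle S(\chi_Bf),\chi_{B^c}\psi\rangle\ge\tfrac14\langle Sf,\psi\rangle-\eta .$$

**Lemma 2.2.** *Let $Y$ be a reflexive Köthe function space on $[0,1]$. For every operator $T$ on $Y$ there is $\phi\in L_\infty$ such that $T-M_\phi$ is diffuse.*

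*Proof.* Let $h$ be a random sign which takes independent symmetric values on the dyadic intervals $I$ of length $2^{-n}$. Put
$$\Delta_nT=\mathbb E\,M_hTM_h=\sum_I M_ITM_I .$$
Then $\|\Delta_nT\|\le\|T\|$. By reflexivity the sequence $(\Delta_nT)$ has a cluster point in the weak operator topology. This cluster point commutes with $M_A$ for every dyadic $A$, so it equals some $M_\phi$.

Put $S=T-M_\phi$. Then $0$ is a cluster point of $\Delta_nS=\Delta_nT-M_\phi$. With $B=\{h=1\}$ we have
$$\mathbb E\,M_{B^c}SM_B=\tfrac14(S-\Delta_nS).$$
Choose $n$ with $|\langle(\Delta_nS)f,\psi\rangle|<\eta$. Some value of $B$ then satisfies the required inequality. ∎

## 3. A norm on sequences of functions

Put $n_0=1$ and, for $j\ge1$,
$$m_j=2^{2^j},\qquad n_j=(4n_{j-1})^{2^{j+2}},\qquad t_j=4^{-n_j}.$$
Then $m_{j+1}=m_j^2$ and
$$(4n_{j-1})^{2^{j+1}+1}\le n_j/m_j^2. \tag{3.1}$$
For $f\in L_1[0,1]$ and $l\ge1$ define
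$$p_l(f)=2^{-l}t_l^{-1}\sup\Big\{\int_A|f|\,d\lambda:\ \lambda(A)\le t_l\Big\}.$$
The supremum is unchanged if only dyadic sets are used. Clearly
$$2^{-l}\|f\|_1\le p_l(f)\le 2^{-l}\min(\|f\|_\infty,\ t_l^{-1}\|f\|_1). \tag{3.2}$$

In this section a *vector* is a sequence $x=(x(l))_{l\ge1}$ of functions in $L_1[0,1]$. For an interval $E\subset\mathbb N$, the vector $Ex$ is obtained by replacing the entries outside $E$ by zero. We say that $x$ is *supported in* $E$ if $x=Ex$. For a bounded function $u$ we put $ux=(u\,x(l))_l$.

Vectors are *successive*, written $x_1<x_2<\cdots$, if they are supported in nonempty finite intervals $E_1<E_2<\cdots$. We abbreviate $\sum_{k\in K}x_k$ to $x_K$.

Let $\mathcal Q$ be the countable set of finitely supported vectors whose entries are nonnegative, rational-valued dyadic step functions. For $g\in\mathcal Q$ put
$$g[x]=\sum_l\int g(l)\,|x(l)|\,d\lambda,\qquad \hat g=\sum_l g(l).$$
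Consider the tuples $(j;g_1,\dots,g_k)$ with $j$ odd, $k\ge0$ and $g_s\in\mathcal Q$. Fix an injection $\kappa$ from these tuples into the positive even integers such that
$$m_{\kappa(j;g_1,\dots,g_k)}\ge n_j^2 .$$

Let $D_0,D_1,\dots$ be the smallest subsets of $\mathcal Q$ with the following four properties, where $D=\bigcup_{j\ge0}D_j$.

**(D1)** For each $l$ and each dyadic $A$ with $\lambda(A)\le t_l$, the set $D_0$ contains the vector whose $l$-th entry is $2^{-l}t_l^{-1}\chi_A$ and whose other entries vanish.

**(D2)** If $j\ge2$ is even, $d\le n_j$, and $g_1<\dots<g_d$ belong to $D$, then $m_j^{-1}\sum_s g_s\in D_j$.

**(D3)** If $j$ is odd, $d\le n_j$, $g_1<\dots<g_d$, and $g_s\in D_{\kappa(j;g_1,\dots,g_{s-1})}$ for every $s$, then $m_j^{-1}\sum_s g_s\in D_j$. Such a sequence $(g_s)$ is called *$j$-special*.

**(D4)** If $g\in D_j$, $E$ is an interval and $B$ is dyadic, then $\chi_BEg\in D_j$.

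Define $\|x\|=\sup_{g\in D}g[x]$. This quantity is subadditive and homogeneous, and it is monotone in the moduli of the entries. By (D1), and by induction along the construction of $D$,
$$\sup_l p_l(x(l))\le\|x\|\le\sum_l p_l(x(l)). \tag{3.3}$$
By (D2) and (D4), if $j$ is even, $d\le n_j$ and $x_1<\dots<x_d$, then
$$\Big\|\sum_k x_k\Big\|\ge m_j^{-1}\sum_k\|x_k\|. \tag{3.4}$$
For $i\ge1$, each $g\in D_i$ is a restriction, as in (D4), of an element given by (D2) or (D3). Hence there are intervals $F_1<\dots<F_d$, with $d\le n_i$, such that for all $x$
$$g[x]\le m_i^{-1}\sum_s\|F_sx\|. \tag{3.5}$$

The next lemma is a simple form of the "basic inequality" of [2].

**Lemma 3.1.** *Let $j\ge1$ and $\theta\ge m_j^{-2}$. Let $x_1<\dots<x_N$ satisfy $\|x_k\|\le1$. Suppose that*
$$g[x_K]\le\theta|K|+2$$
*for all $K\subset\{1,\dots,N\}$ and all $g\in D_i$ with $i\ge j$. Then, for all $K$,*
$$\|x_K\|\le\theta|K|+n_jm_j^{-2}.$$
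*Moreover, if $g\in D_i$ with $1\le i<j$, then $g[x_K]\le m_i^{-1}\theta|K|+n_jm_j^{-2}$.*

*Proof.* Let $x_k$ be supported in $E_k$, where $E_1<\dots<E_N$. First consider $g\in D_i$ with $1\le i<j$. Take $F_1<\dots<F_d$ as in (3.5), so that $d\le n_{j-1}$.

Let $K_0$ be the set of $k\in K$ for which $E_k$ meets at least two of the $F_s$. Each such $E_k$ contains the right endpoint of some $F_s$, so $|K_0|\le d$. Let $K_s$ be the set of $k\in K\setminus K_0$ for which $E_k$ meets $F_s$. The sets $K_s$ are disjoint, and
$$g[x_K]\le n_{j-1}+m_i^{-1}\sum_{s=1}^d\|x_{K_s}\|. \tag{3.6}$$

Put $b=4n_{j-1}$. We show by induction on $r\ge0$ that, for all $K$,
$$\|x_K\|\le\max(\theta,2^{-r})|K|+b^r. \tag{3.7}$$
For $r=0$ this is the triangle inequality. Let $r\ge1$ and $g\in D_i$. If $i=0$, then $g[x_K]\le1$. If $i\ge j$, the hypothesis gives the required bound. If $1\le i<j$, then (3.6) and the inductive hypothesis give
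$$g[x_K]\le n_{j-1}+\tfrac12\max(\theta,2^{1-r})|K|+n_{j-1}b^{r-1}\le\max(\theta,2^{-r})|K|+b^r .$$
This proves (3.7).

Now take $r=2^{j+1}$, so that $2^{-r}=m_j^{-2}\le\theta$. The first assertion follows from (3.7) and (3.1). The second follows by inserting (3.7) in (3.6), since $n_{j-1}(1+b^r)\le b^{r+1}\le n_jm_j^{-2}$. ∎

A sequence $x_1<x_2<\cdots$ is *rapidly increasing* if $\|x_k\|\le1$ for all $k$, and
$$g[x_K]\le |K|/m_i+2$$
for all finite $K$, all $i\ge1$ and all $g\in D_i$. This property is preserved by passing to subsequences and by changing signs.

A finitely supported vector $x$ is *$j$-exact* if $\|x\|\le1$ and
$$g[x]\le 1/\min(m_i,m_j)\qquad(g\in D_i,\ i\ge1,\ i\ne j).$$
If $x$ is $j$-exact, then so are $-x$ and $\chi_Bx$.

**Lemma 3.2.** *If $(x_k)$ is rapidly increasing and $|K|=n_j$, then $x=\frac{m_j}{2n_j}x_K$ is $j$-exact.*

*Proof.* Apply Lemma 3.1 with $\theta=1/m_j$. It gives $\|x\|\le\frac12(1+m_j^{-1})\le1$. For $g\in D_i$ with $1\le i<j$, it gives $g[x]\le\frac12(m_i^{-1}+m_j^{-1})\le m_i^{-1}$. For $g\in D_i$ with $i>j$, the definition of a rapidly increasing sequence gives
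$$g[x]\le\frac{m_j}{2m_i}+\frac{m_j}{n_j}\le\frac1{m_j}. \qquad ∎$$

**Lemma 3.3.** *Let $j$ be odd, and let $g_1<\dots<g_{n_j}$ be $j$-special. Put $j_k=\kappa(j;g_1,\dots,g_{k-1})$. Suppose that $x_1<\dots<x_{n_j}$, that $x_k$ is $j_k$-exact, and that $g_s[x_k]=0$ for all $s,k$. Then*
$$\Big\|\sum_k x_k\Big\|\le 2n_j/m_j^2 .$$

*Proof.* It suffices to check the hypothesis of Lemma 3.1 with $\theta=m_j^{-2}$. The integers $j_k$ are distinct, and $m_{j_k}\ge n_j^2$.

Let $g\in D_i$ with $i>j$. Then $g[x_k]\le m_j^{-2}+n_j^{-2}$, except for at most one $k$, for which $g[x_k]\le1$. Thus $g[x_K]\le\theta|K|+2$.

Let $g\in D_j$. Then $g$ is dominated by $m_j^{-1}\sum_{s\le d}g_s'$ for some $j$-special sequence $(g'_s)$. If $g'_s=g_s$ for all $s\le d$, then $g[x_K]=0$. Otherwise let $t$ be the first index with $g'_t\ne g_t$. The terms with $s<t$ vanish on every $x_k$.

For $s\ge t$ put $i_s=\kappa(j;g_1',\dots,g'_{s-1})$. Since $\kappa$ is injective, $i_s=j_k$ only when $s=k=t$. For all other pairs $(s,k)$ with $s\geq t$, exactness gives $g_s'[x_k]\le n_j^{-2}$. There are at most $n_j^2$ such pairs, and $g_t'[x_t]\le1$. Hence $g[x_K]\le2/m_j\le 2$. ∎

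**Lemma 3.4.** *Let $u_1<u_2<\cdots$ be nonzero vectors and let $N\ge2$. Their linear span contains a vector $x$ with $\|x\|\ge1/4$ such that*
$$\sum_{s=1}^d\|F_sx\|\le1$$
*whenever $F_1<\dots<F_d$ and $d\le N$.*

*Proof.* We first find $v_1<\dots<v_N$ in the span with $\|v_k\|\le1$ and $\|\sum v_k\|\ge N/2$. If there are none, then $\|\sum v_k\|\le\frac N2\max\|v_k\|$ for all $v_1<\dots<v_N$ in the span. By iteration, a sum of $N^r$ of the vectors $u_k/\|u_k\|$ has norm at most $(N/2)^r$.

Take $j$ even with $4n_{j-1}\ge N$, and put $r=2^j+1$. Then $N^r\le n_j$, so by (3.4) the same sum has norm at least $N^r/m_j$. This is impossible, since $2^r>m_j$.

Put $x=\frac1{2N}\sum v_k$. Two families of at most $N$ successive intervals have fewer than $2N$ intersecting pairs. The required estimate follows. ∎

## 4. The space $X$

For $f\in L_1[0,1]$ put $Jf=(f,f,\dots)$ and
$$\|f\|=\|Jf\|=\sup_{g\in D}\int\hat g\,|f|\,d\lambda .$$
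By (3.2) and (3.3), $\frac12\|f\|_1\le\|f\|\le\|f\|_\infty$. By Fatou's lemma the functions of finite norm form a Köthe function space. We define $X$ to be the closure of $L_\infty$ in this space.

**Lemma 4.1.** *The space $X$ is a separable order-continuous Köthe function space. For $f\in X$ and $L\ge1$:*

*(a) $\|f\|_2\le3\|f\|$;*

*(b) $\|[1,L]Jf\|\le t_L^{-1}\|f\|_1$;*

*(c) $\|(L,\infty)Jf\|\to0$ as $L\to\infty$.*

*Proof.* The space $X$ is invariant under multiplication by bounded functions, so it is a Köthe function space. We have
$$\|\chi_A\|\le\sum_l2^{-l}\min(1,\lambda(A)/t_l),$$
which tends to $0$ with $\lambda(A)$. Since $L_\infty$ is dense in $X$, order-continuity and separability follow.

The decreasing rearrangement of $|f|$ satisfies $f^*(t_l)\le2^lp_l(f)\le 2^l\|f\|$. With $t_0=1$ we get
$$\|f\|_2^2\le\sum_{l\ge1}t_{l-1}4^l\|f\|^2\le9\|f\|^2 ,$$
which is (a). Part (b) follows from (3.2) and (3.3). So does (c) for bounded $f$, and the general case follows by density. ∎

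The next lemma says that $X$ is close to $L_\infty$. It reflects the familiar behaviour of Rademacher sums in such spaces; compare [18].

**Lemma 4.2.** *Let $c>0$. The following holds for all sufficiently large $j$. If $f_1,\dots,f_{n_j}\in X$ satisfy $\|f_k\|\le1$ and $\|f_k\|_1\ge c$, then there are $\epsilon_k=\pm1$ with*
$$\Big\|\sum_k\epsilon_kf_k\Big\|\ge c\,2^{-j-1}n_j .$$
*Consequently the inclusion of $X$ in $L_1$ is strictly singular.*

*Proof.* The function $F=n_j^{-1}\sum|f_k|$ satisfies $\|F\|_1\ge c$ and $\|F\|_2\le3$. By the Cauchy–Schwarz inequality, the set $\{F\ge c/2\}$ has measure at least $c^2/36$. It therefore has a subset $A$, of measure at least $2^{-n_j}c^2/36$, on which $|f_k|=\epsilon_kf_k$ for fixed $\epsilon_k$. For large $j$ we have $\lambda(A)\ge t_j$. Hence $p_j(\sum\epsilon_kf_k)\ge2^{-j}cn_j/2$.

Now suppose that $\|f\|\le C\|f\|_1$ on an infinite-dimensional subspace. Choose in it a sequence $(f_k)$ which is orthogonal in $L_2$ and normalized in $X$. Then
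$$\Big\|\sum_{k\le n_j}\epsilon_kf_k\Big\|\le3C\sqrt{n_j}$$
for all choices of $\epsilon_k$. For large $j$ this contradicts the first part, applied with $c=1/C$. ∎

We call $(f_k)\subset X$ a *test sequence* if there is a rapidly increasing sequence $(x_k)$ with $\|Jf_k-x_k\|\le2^{-k}$. Subsequences of test sequences are test sequences, and $\|f_k\|\le2$. By Lemma 3.2,
$$\Big\|\sum_{k\in K}\epsilon_kf_k\Big\|\le 2n_j/m_j+1\qquad(|K|=n_j,\ \epsilon_k=\pm1). \tag{4.1}$$

**Lemma 4.3.** *Let $Y_1,Y_2,\dots$ be infinite-dimensional subspaces of $X$. There is a test sequence with $f_k\in Y_k$ and $\|f_k\|\ge1/8$. The construction is recursive, so $Y_k$ may be chosen after $f_1,\dots,f_{k-1}$.*

*Proof.* We choose $f_k$, $x_k$ and integers $j_1<j_2<\cdots$, starting with $j_1=1$. Suppose that $j_k$ and the earlier terms have been chosen, and put $\eta=2^{-k-2}$.

By Lemmas 4.1 and 4.2 there are unit vectors $y_r\in Y_k$ and successive vectors $u_r$, supported beyond $x_1,\dots,x_{k-1}$, with $\|Jy_r-u_r\|\le\eta2^{-r-1}$. Let $x_k=\sum a_ru_r$ be given by Lemma 3.4 with $N=n_{j_k}$, and put $f_k=\sum a_ry_r$.

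Since $\|x_k\|\le1$ and $\|u_r\|\ge1/2$, we have $|a_r|\le2$. Therefore $\|Jf_k-x_k\|\le\eta$ and $\|f_k\|\ge1/8$. Finally choose $j_{k+1}>j_k$ so that
$$m_{j_{k+1}}\ge2^k\sum_lp_l(x_k(l)).$$

Let $g\in D_i$ with $i\ge1$. If $i\le j_k$, then (3.5) gives $g[x_k]\le1/m_i$. If $i\ge j_{k+1}$, then (3.5) and (3.3) give $g[x_k]\le2^{-k}$. At most one $k$ satisfies $j_k<i<j_{k+1}$, and for it $g[x_k]\le1$. Hence $(x_k)$ is rapidly increasing. ∎

**Proposition 4.4.** *The space $X$ is reflexive.*

*Proof.* Let $Y$ be an infinite-dimensional subspace, and take a test sequence in $Y$ with $\|f_k\|\ge1/8$. By (4.1) it is weakly null. So $Y$ fails the Schur property and is not isomorphic to $\ell_1$.

For $k\ge4$ we have $\|x_k\|\ge1/16$. By (3.4), for even $j$, a sum of $n_j$ such terms $f_k$ has norm at least $n_j/(16m_j)-1$. Thus no subsequence is equivalent to the unit vector basis of $c_0$. Every seminormalized weakly null sequence in $c_0$ has such a subsequence, so $Y$ is not isomorphic to $c_0$. Now apply (F1). ∎

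## 5. Operators on $X$

**Proposition 5.1.** *If $S$ is a diffuse operator on $X$ and $(f_k)$ is a test sequence, then $\|Sf_k\|\to0$.*

*Proof.* Suppose not. After passing to a subsequence and multiplying $S$ by a positive constant, we may assume that $\|Sf_k\|>1$ for all $k$. Let $(x_k)$ be the associated rapidly increasing sequence.

We first show that $\|Sf_k\|_1\to0$. Otherwise Lemma 4.2, applied to a subsequence of $Sf_k/(2\|S\|)$, gives a constant $c'>0$ with the following property. For all large $j$, some signed sum of $n_j$ of the functions $Sf_k$ has norm at least $c'2^{-j}n_j$. This contradicts (4.1), since $2^{-j}m_j\to\infty$.

By Lemma 4.1(b), $\|[1,L]JSf_k\|\to0$ for each $L$. We may therefore pass to a further subsequence and find intervals $E_1<E_2<\cdots$ and $g_k\in D$ such that $x_k$ and $g_k$ are supported in $E_k$, and $g_k[JSf_k]>1/2$. Put $\psi_k=\operatorname{sgn}(Sf_k)\,\hat g_k$. Then
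$$|\psi_k|\le\hat g_k,\qquad\langle Sf_k,\psi_k\rangle>1/2 .$$

**Claim.** *Let $i\geq 2$ be even, $L\ge1$ and $\eta>0$. There are $f\in X$, an $i$-exact vector $x$, an element $g\in D_i$ and $\psi\in L_\infty$, such that $x$ and $g$ are supported in a finite interval beyond $L$, and*
$$\|Jf-x\|<\eta,\qquad g[x]=0,\qquad|\psi|\le\hat g,\qquad\langle Sf,\psi\rangle>1/20 .$$

To prove the claim, choose a set $K$ of $n_i$ indices, so large that $E_k$ lies beyond $L$ for $k\in K$ and $\sum_{k\in K}2^{-k}<\eta$. For $\epsilon_k=\pm1$ put
$$f'=\frac{m_i}{2n_i}\sum_{k\in K}\epsilon_kf_k,\qquad x'=\frac{m_i}{2n_i}\sum_{k\in K}\epsilon_kx_k,$$
$$\psi'=\frac1{m_i}\sum_{k\in K}\epsilon_k\psi_k,\qquad g'=\frac1{m_i}\sum_{k\in K}g_k .$$
Then $x'$ is $i$-exact by Lemma 3.2, and $\|Jf'-x'\|<\eta$. Also $g'\in D_i$ and $|\psi'|\le\hat g'$.

The average of $\langle Sf',\psi'\rangle$ over all choices of $(\epsilon_k)$ exceeds $1/4$. Fix a choice for which $\langle Sf',\psi'\rangle>1/4$. Since $S$ is diffuse, there is a dyadic set $B$ with
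$$\langle S(\chi_Bf'),\chi_{B^c}\psi'\rangle>1/20 .$$
The claim now holds with $f=\chi_Bf'$, $x=\chi_Bx'$, $g=\chi_{B^c}g'$ and $\psi=\chi_{B^c}\psi'$.

Fix an odd $j$. Apply the claim $n_j$ times to obtain $f^k,x^k,g^k,\psi^k$, for $1\le k\le n_j$. At the $k$-th step take $i=\kappa(j;g^1,\dots,g^{k-1})$ and $\eta=1/n_j$, and take $L$ beyond the intervals already used.

The sequence $(g^k)$ is $j$-special, and $g^s[x^k]=0$ for all $s,k$. By Lemma 3.3, for all $\epsilon_k=\pm1$,
$$\Big\|\sum_k\epsilon_kf^k\Big\|\le 2n_j/m_j^2+1\le3n_j/m_j^2 .$$
On the other hand, $g=m_j^{-1}\sum g^k$ belongs to $D$, and $|m_j^{-1}\sum\epsilon_k\psi^k|\le\hat g$. So $m_j^{-1}\sum\epsilon_k\psi^k$ has norm at most one in $X^*$. Averaging over $(\epsilon_k)$, we obtain
$$\frac{3n_j}{m_j^2}\|S\|\ \ge\ \mathbb E\Big\langle S\sum_k\epsilon_kf^k,\ \frac1{m_j}\sum_k\epsilon_k\psi^k\Big\rangle\ >\ \frac{n_j}{20m_j}.$$
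Thus $\|S\|>m_j/60$ for every odd $j$, which is impossible. ∎

**Theorem 5.2.** *For every operator $T$ on $X$ there is a unique $\delta(T)\in L_\infty$ such that $T-M_{\delta(T)}$ is strictly singular. The map $\delta$ is a unital algebra homomorphism. For every test sequence $(f_k)$,*
$$\|Tf_k-\delta(T)f_k\|\to0 .$$

*Proof.* By Proposition 4.4 and Lemma 2.2 we can write $T=M_\phi+S$ with $S$ diffuse. By Proposition 5.1, $S$ tends to zero on every test sequence. By Lemma 4.3 it is therefore strictly singular.

A nonzero multiplication operator is bounded below on some $X(A)$ with $\lambda(A)>0$. Since $\lambda$ is nonatomic, this subspace is infinite-dimensional. So no nonzero multiplication operator is strictly singular, and $\phi$ is unique. The map $\delta$ is a homomorphism because the strictly singular operators form an ideal. ∎

## 6. Isomorphisms onto Banach lattices

Throughout this section $U$ is an isomorphism of $X$ onto a Banach lattice $Y$. By (F2) we regard $Y$ as an order-continuous Köthe function space on a probability space $(\Omega,\mu)$. We do not assume that $\mu$ is nonatomic. Put $\Lambda=\|U\|\,\|U^{-1}\|$, and for $h\in L_\infty(\mu)$ define
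$$\pi(h)=U^{-1}M_hU,\qquad\rho(h)=\delta(\pi(h)).$$
Both maps are unital algebra homomorphisms, and $\|\pi(h)\|\le\Lambda\|h\|_\infty$. If $h$ is a sign, so is $\rho(h)$.

Write $\pi(B)$ for $\pi(\chi_B)$. The function $\rho(\chi_B)$ is the indicator of a set, which we denote by $\rho B$. The map $B\mapsto\rho B$ preserves complements and finite unions.

We record two consequences of Theorem 5.2.

**(6.1)** For every $h\in L_\infty(\mu)$ and every test sequence, $\|\pi(h)f_k-\rho(h)f_k\|\to0$.

**(6.2)** If $A\subset\rho B$, $\lambda(A)>0$ and $\eta>0$, then $X(A)$ has an infinite-dimensional subspace on which $\|f-\pi(B)f\|\le\eta\|f\|$.

For (6.2), note that $I-\pi(B)$ agrees on $X(A)$ with the strictly singular operator $M_{\rho B}-\pi(B)$, and apply (F3).

**Lemma 6.1.** *If $\lambda(A)>0$, there are disjoint sets $B_1,B_2,\dots\subset\Omega$ with $\lambda(A\cap\rho B_k)>0$ for all $k$.*

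*Proof.* It is enough to show that every set $A$ of positive measure can be *split*: there is $B$ such that $A\cap\rho B$ and $A\setminus\rho B$ both have positive measure. The lemma then follows by splitting repeatedly.

Suppose that $A$ cannot be split. Then $\mathcal F=\{B:A\subset\rho B\}$ is an ultrafilter in the measure algebra of $\mu$. It contains no atom $B$, because for an atom $\pi(B)$ has rank one and so $\rho B$ is null.

For every $\eta>0$, we can partition $\Omega$ into finitely many sets, each of which is an atom or has measure less than $\eta$. Hence $\mathcal F$ contains a decreasing sequence $(C_n)$ with $\mu(C_n)\to0$. By order-continuity, $\pi(C_n)f\to0$ for every $f\in X$.

Using (6.2) and Lemma 4.3, choose recursively integers $q_1<q_2<\cdots$ and a test sequence $(f_k)$ in $X(A)$ such that
$$\|f_k\|\ge1/8,\qquad\|f_k-\pi(C_{q_k})f_k\|\le2^{-k},\qquad\|\pi(C_{q_{k+1}})f_k\|\le2^{-k}.$$
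The sets $G_k=C_{q_k}\setminus C_{q_{k+1}}$ are disjoint, and $\|f_k-\pi(G_k)f_k\|\to0$.

Put $G=\bigcup_kG_{2k}$. Then $\pi(G)f_k-f_k\to0$ along the even integers, while $\pi(G)f_k\to0$ along the odd integers. But $A$ is not split by $G$. So either $\chi_{\rho G}f_k=f_k$ for all $k$, or $\chi_{\rho G}f_k=0$ for all $k$. Both alternatives contradict (6.1). ∎

For a finite partition $\mathcal P$ of $\Omega$, let $h$ be a random sign taking independent symmetric values on the members of $\mathcal P$. Put
$$W_{\mathcal P}=\mathbb E\,\pi(h)M_{\rho(h)}=\sum_{B\in\mathcal P}\pi(B)M_{\rho B}.$$
Then $\|W_{\mathcal P}\|\le\Lambda$. Direct the partitions by refinement, and let $W$ be a cluster point of this net in the weak operator topology.

If $\mathcal P$ refines $\{B,B^c\}$, then $\pi(B)W_{\mathcal P}=W_{\mathcal P}M_{\rho B}$. Hence, for all $B$,
$$\pi(B)W=WM_{\rho B}. \tag{6.3}$$
Each $I-W_{\mathcal P}$ is strictly singular. That property need not pass to weak operator limits, so the following lemma requires an argument.

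**Lemma 6.2.** *The operator $I-W$ is strictly singular.*

*Proof.* Suppose not. Then $|\delta(I-W)|\ge c>0$ on a set $A$ of positive measure. Let $(B_k)$ be given by Lemma 6.1. By (6.2) and Lemma 4.3 there is a test sequence with
$$f_k\in X(A\cap\rho B_k),\qquad\|f_k\|\ge1/8,\qquad\|f_k-\pi(B_k)f_k\|\to0 .$$
By Theorem 5.2, $\|f_k-Wf_k\|>c/9$ for all large $k$. After discarding finitely many terms, we may assume this for all $k$.

Closed balls are weakly closed. So for each $k$ there is a partition $\mathcal P$ with $\|f_k-W_{\mathcal P}f_k\|>c/9$. Since $W_{\mathcal P}$ is an average, there is a sign $h_k$ with
$$\|f_k-\pi(h_k)(\rho(h_k)f_k)\|>c/9 .$$
As $\pi(h_k)^2=I$, it follows that
$$\|\pi(h_k)f_k-\rho(h_k)f_k\|>c/(9\Lambda). \tag{6.4}$$

Let $h$ be a sign which agrees with $h_k$ on $B_k$ for every $k$. Then $\rho(h)=\rho(h_k)$ on $\rho B_k$, and so $\rho(h)f_k=\rho(h_k)f_k$. Moreover $\pi(h-h_k)\pi(B_k)=0$, which gives
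$$\|\pi(h)f_k-\pi(h_k)f_k\|\le2\Lambda\|f_k-\pi(B_k)f_k\|\to0 .$$
Thus (6.4) contradicts (6.1). ∎

**Theorem 6.3.** *There are a nonvanishing function $a\in Y$ and a measurable map $\sigma:\Omega\to[0,1]$ with the following properties. The map $\sigma$ induces an isomorphism of measure algebras. The formula $Vf=a\cdot f\circ\sigma$ defines an isomorphism of $X$ onto $Y$, and $U-V$ is strictly singular. In particular $Y$ is lattice isomorphic to $X$, and has no atoms.*

*Proof.* By Lemma 6.2 and (F3), $W$ is Fredholm of index zero. By (6.3) its kernel is invariant under every $M_{\rho B}$.

Suppose that $0\ne f\in\ker W$, and apply Lemma 6.1 to the support of $f$. The functions $\chi_{\rho B_k}f$ are nonzero and disjoint, and they lie in $\ker W$. This is impossible, since $\ker W$ is finite-dimensional. Hence $W$ is injective, and therefore invertible.

Put $V=UW$. This is an isomorphism onto $Y$, and $U-V=U(I-W)$ is strictly singular. By (6.3),
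$$M_BV=VM_{\rho B}.$$
If $\rho B$ is null, then $M_BV=0$, so $B$ is null. If $A\subset[0,1]$, then the projection $VM_AV^{-1}$ commutes with every $M_B$. By Lemma 2.1 it equals some $M_B$, and then $A=\rho B$. Thus $\rho$ is a Boolean isomorphism between the two measure algebras.

Its inverse preserves countable suprema. Sikorski's theorem states that a $\sigma$-homomorphism from the Borel sets of $[0,1]$ into a measure algebra is induced by a measurable map ([12], Theorem 15.9). So there is $\sigma:\Omega\to[0,1]$ with $\rho(\sigma^{-1}A)=A$ for all Borel $A$.

Put $a=V1$. Then $V\chi_A=a\chi_{\sigma^{-1}A}$, so $Vf=a\cdot f\circ\sigma$ for simple $f$. The formula extends to all $f\in X$ by density, on passing to almost everywhere convergent subsequences. Since $V$ is onto, $a\ne0$ almost everywhere. Finally, $f\mapsto|a|\cdot f\circ\sigma$ is a lattice isomorphism of $X$ onto $Y$. ∎

## 7. Hyperplanes and complemented subspaces

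**Theorem 7.1.** *No proper subspace of finite codimension in $X$ is isomorphic to a Banach lattice.*

*Proof.* Suppose that a subspace of codimension $d\ge1$ is isomorphic to a Banach lattice $Z$. Then $X$ is isomorphic to the Banach lattice $Z\oplus_1\ell_1^d$, which has an atom. This contradicts Theorem 6.3. ∎

**Theorem 7.2.** *Let $Z$ be an infinite-dimensional complemented subspace of $X$.*

*(1) There is a set $A$ of positive measure such that $Z$ is isomorphic either to $X(A)\oplus\mathbb R^d$ for some $d\ge0$, or to a proper subspace of finite codimension in $X(A)$. In the second case $Z$ is not isomorphic to a Banach lattice.*

*(2) The space $Z$ has no unconditional basis. In particular, no sequence of nonzero disjoint elements of $X$ spans a complemented subspace.*

*Proof.* (1) Let $P$ be a projection onto $Z$. Then $\delta(P)=\chi_A$ for some $A$. This set has positive measure, because a projection of infinite rank is not strictly singular.

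Consider $P:X(A)\to Z$ and $M_A:Z\to X(A)$. Both compositions differ from the identity by strictly singular operators, so both maps are Fredholm. This gives the two alternatives, according to the sign of the index. In the second case $Z\oplus X(A^c)$ is isomorphic to a proper subspace of finite codimension in $X$, and Theorem 7.1 applies.

(2) Suppose that $(e_n)$ is an unconditional basis of $Z$. For $L\subset\mathbb N$, let $P_L$ be $P$ followed by the basis projection onto $[e_n:n\in L]$. Write $\delta(P_L)=\chi_{A_L}$.

If $L$ is infinite, then $\lambda(A_L)>0$. If $L\cap L'$ is finite, then $P_LP_{L'}$ has finite rank, so $A_L\cap A_{L'}$ is null. An uncountable almost disjoint family of infinite subsets of $\mathbb N$ now gives uncountably many essentially disjoint sets of positive measure. This is impossible. ∎

We end by comparing Theorem 7.1 with the isometric theory.

**Proposition 7.3.** *(1) For every $\epsilon>0$ there is an equivalent lattice norm on $X$ for which a hyperplane is the range of a projection of norm at most $1+\epsilon$.*

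*(2) Suppose that an order-continuous Köthe function space on $([0,1],\lambda)$ has a hyperplane which is the range of a projection of norm one. Then the space is isomorphic to its hyperplanes.*

*Proof.* (1) For $0<\eta<1$ put
$$\|f\|_\eta^2=\|f\|_2^2+\eta^2\|f\|^2 .$$
By Lemma 4.1(a) this is an equivalent lattice norm. Let $c=\int f\,d\lambda$. Since $\|1\|\le1$,
$$\|f-c\|_\eta^2\le\|f\|_2^2-c^2+\eta^2(\|f\|+|c|)^2\le\|f\|_2^2+\frac{\eta^2}{1-\eta^2}\|f\|^2\le\frac{\|f\|_\eta^2}{1-\eta^2}.$$
So the projection $f\mapsto f-\int f\,d\lambda$ has norm at most $(1-\eta^2)^{-1/2}$.

(2) The kernel of the projection is spanned by a nonzero Flinn element $u$, in the terminology of [11]. Theorem 4.3 of [11] shows that, on the band generated by $u$, the norm is a weighted $L_2$-norm. The space therefore has a complemented copy of $\ell_2$, and so is isomorphic to its hyperplanes. ∎
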